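\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\vp}{\varphi}
\newcommand{\p}{\partial}
\newcommand{\lap}{\Delta}
\newcommand{\norm}[1]{\Vert #1 \Vert}
\newcommand{\abs}[1]{\vert #1 \vert}
\newcommand{\set}[1]{\{ #1 \}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Composite Membranes and Maximizing Flows]{Optimal Regularity of Composite Membranes with Arbitrary Materials and of Energy Maximizing Flows in $\R^2$}
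\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study two optimization problems over the rearrangements of an arbitrary bounded function in a plane domain: minimizing the fundamental frequency of a membrane, and maximizing the kinetic energy of an ideal fluid. For every local optimizer, the eigenfunction or stream function $u$ is locally $C^{1,1}$, with a bound that is independent of the distribution of the density or vorticity. In particular, in a smooth domain, every energy maximizing Euler flow with vorticity $\om \geq 0$ satisfies
\[
\norm{D^2u}_\infty \leq C(\Om)\norm{\om}_\infty .
\]
We also prove that $D^2u$ is continuous wherever $\lap u$ is, and that $Du \neq 0$ on every interface.
\end{abstract}
\maketitle

\section{Introduction}\label{s-intro}
Let $\Om \subset \R^2$ be a bounded domain and $\rho_0 \in L^\infty(\Om)$. Denote by $\RR(\rho_0)$ the class of rearrangements of $\rho_0$, that is, of functions $\rho$ with $\abs{\set{\rho>\si}} = \abs{\set{\rho_0>\si}}$ for all $\si$. This paper concerns the regularity of the optimizers in two problems on this class. The first is
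\begin{equation}\label{e_membrane}
\min_{\rho \in \RR(\rho_0)} \la(\rho), \qquad \la(\rho) = \inf\Big\{\int_\Om \abs{Dv}^2 : v \in H^1_0(\Om),\ \int_\Om \rho v^2 = 1\Big\},
\end{equation}
where $\rho_0>0$ on a set of positive measure. It asks how to spread a given stock of materials over a membrane so that its fundamental tone is lowest, see \cite{CM, CEP}. We write $u$ for the positive eigenfunction. If $V$ minimizes the first eigenvalue $\mu$ of $-\lap+V$ among the rearrangements of a bounded potential, then $\mu - V$ solves \eqref{e_membrane} in its own class. So \eqref{e_membrane} contains the composite membrane problem of \cite{CGIKO}, where $V = \alpha\chi_D$, for every $\alpha>0$.

The second problem is
\begin{equation}\label{e_flow}
\max_{\rho \in \RR(\rho_0)} \frac12 \int_\Om \rho\, G\rho ,
\end{equation}
where $G$ is the inverse of the Dirichlet Laplacian. Here $\rho$ is the vorticity of an ideal fluid, $u = G\rho$ is the stream function, and the integral is the kinetic energy. This is the variational principle of Kelvin and Arnold \cite{AK}. Burton proved that maximizers exist and are steady solutions of the Euler equations \cite{B87, B89}, and that strict local maximizers in simply connected domains are nonlinearly stable \cite{B05}.

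We consider local optimizers with respect to the $L^1$ distance. They satisfy
\begin{equation}\label{e_el_intro}
-\lap u = \la f(u)u \qquad\text{or}\qquad -\lap u = f(u),
\end{equation}
where $f$ is an unknown bounded nondecreasing function. It can have infinitely many jumps, or be continuous without being Dini continuous. Linear theory gives $u \in W^{2,p}_{loc}$ for $p<\infty$ and a log-Lipschitz gradient. The equation alone does not give a Lipschitz gradient, as is shown by the flow of Bahouri and Chemin \cite{BC} and by the example of Andersson and Weiss \cite{AW}. With the opposite monotonicity of $f$, all solutions are $C^{1,1}$ by a theorem of Shahgholian \cite{Sh}. Further sufficient conditions on $f$ are in \cite{IMN}.

More is known when there are only two materials. Chanillo, Kenig and To \cite{CKT} proved that minimizers of the composite membrane problem in the physical range are $C^{1,1}$ and that $\p\set{u>c}$ is analytic. Monneau and Weiss \cite{MW} treated the planar minimizers for $-\lap u = \chi_{\set{u>0}}$. Ferreri, Mazari-Fouquer and Prunier \cite{FMP} recently obtained smooth interfaces for a large class of planar control problems with two-valued optimizers. These proofs classify blow-ups at a single jump of $f$, and rule out critical points there. For a general $\rho_0$ this approach is not available, since saddle points do occur and there is no limiting equation that detects the growth of $D^2u$. We know of no earlier $C^{1,1}$ result for general $\rho_0$, in either problem.

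Let $d(x) = \dist(x,\p\Om)$ and $0<\beta<1$. In section \ref{s_C11} we show the following two theorems.

\begin{thm}\label{t_membrane}
Let $\rho$ be a local minimizer of \eqref{e_membrane} and $m = \la(\rho)\norm{\rho_0}_\infty$. Then $u \in C^{1,1}_{loc}(\Om)$ and
\[
\abs{D^2u} \leq C(m + d^{-2})\,u \quad\text{a.e.},
\]
with an absolute constant $C$. If $\p\Om \in C^{2,\beta}$, then $\norm{D^2u}_\infty \leq C(\Om)\,m\norm{u}_\infty$.
\end{thm}

\begin{thm}\label{t_flow}
Let $\rho$ be a local maximizer of \eqref{e_flow}. Then $u \in C^{1,1}_{loc}(\Om)$ and
\[
\abs{D^2u} \leq C\big(\norm{\rho_0}_\infty + d^{-2}\norm{u}_\infty\big) \quad\text{a.e.},
\]
with an absolute constant $C$. If $\p\Om \in C^{2,\beta}$ and $\rho_0 \geq 0$, then
\[
\norm{D^2u}_\infty \leq C(\Om)\norm{\rho_0}_\infty .
\]
\end{thm}

Thus the Calder\'on--Zygmund inequality holds at the endpoint $p=\infty$ for maximizing flows, and their velocity is Lipschitz however rough $\rho_0$ is. The class $C^{1,1}$ cannot be improved, because $\lap u$ is discontinuous when $\rho_0$ takes two values.

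The discontinuities of $\rho$ are the only obstruction to further regularity. We call a bounded function continuous at $x$ if its essential oscillation on $B_r(x)$ tends to $0$ with $r$. The next two theorems are proved in sections \ref{s_C2} and \ref{s_interface}.

\begin{thm}\label{t_C2}
For a local optimizer of either problem, $D^2u$ is continuous at every point of $\Om$ where $\rho$ is. If the essential range of $\rho_0$ is an interval, in particular if $\rho_0$ is continuous, then $u \in C^2(\Om)$.
\end{thm}

\begin{thm}\label{t_interface}
Suppose that $\rho_0$ takes no values in $(\si_1,\si_2)$, and that $\set{\rho_0 \leq \si_1}$ and $\set{\rho_0 \geq \si_2}$ have positive measure. For a local optimizer of either problem there is a number $c$ such that $\set{\rho \geq \si_2} = \set{u>c}$ up to a null set, and $Du \neq 0$ at every point of $\set{u=c}$.
\end{thm}

By theorem \ref{t_C2}, a maximizing flow with a continuous vorticity distribution is a classical solution of the Euler equations. Theorem \ref{t_interface} covers the whole level set, so the isolated points of $\set{u=c}$ that were expected in \cite{CKT} do not occur. The same proofs give the following.

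\begin{cor}\label{t_semilinear}
Let $F:\R\to\R$ be convex and Lipschitz, and let $u \in H^1(\Om)$ minimize $\int_\Om \frac12\abs{Dv}^2 - F(v)$ for its boundary values. Then $u \in C^{1,1}_{loc}(\Om)$. If $F \in C^1$, then $u \in C^2(\Om)$.
\end{cor}

We follow the harmonic quadratic part $A(r)$ of $u$ as the scale $r$ decreases, a device due to Andersson, Shahgholian and Weiss \cite{ASW}. It changes at a rate bounded by the oscillation of $\lap u$ on the circle of radius $r$. When $A$ is large, $u$ looks like a saddle, and a level that meets one circle crosses all the larger ones. Material can then be traded between scales along that level. Testing with a logarithm, as in \cite{MW, CKT}, shows that after $n$ scales the oscillation is at most of order $\abs{A}/n^2$, which is summable. The main new tool is lemma \ref{t_key}, a form of Arnold's second variation that treats all levels at once and needs no regularity of $f$ or of the level sets. For theorem \ref{t_C2} we must also keep $A$ from rotating, and this comes from the balance of angular momentum.

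All our results are two-dimensional, and we do not address the higher dimensional question raised in \cite{CKT}. In $\R^3$ there are stable solutions of $-\lap u = \chi_{\set{u>0}}$ that are not $C^{1,1}$ \cite{ASW}.

\section{Second variation inequality}\label{s_variation}
We treat the problems together. Let $\Phi(t) = t$ (the \emph{flow case}) or $\Phi(t) = t^2/2$ (the \emph{membrane case}), and set
\[
\E(v,\eta) = \int_\Om \tfrac12\abs{Dv}^2 - \eta\,\Phi(v).
\]
A pair $(u,\rho) \in H^1(\Om)\times L^\infty(\Om)$, with $u>0$ in the membrane case, is a \emph{minimizing configuration} if there is $\ep_0>0$ such that
\begin{equation}\label{e_min}
\E(u,\rho) \leq \E(u+\vp,\eta)
\end{equation}
for all $\vp \in H^1_0(\Om)$ and all $\eta \in \RR(\rho)$ with $\norm{\eta-\rho}_1<\ep_0$.

A local maximizer of \eqref{e_flow} gives such a pair, because $-\frac12\int \eta G\eta$ is the minimum of $\E(\cdot,\eta)$ on $H^1_0$. For a local minimizer of \eqref{e_membrane} the pair is $(u,\la\rho)$ with $\la = \la(\rho)$, because $\E(v,\la\eta) \geq 0 = \E(u,\la\rho)$. In corollary \ref{t_semilinear} we take $\Phi(t)=t$ and $\rho = F'_+(u)$. Indeed, if $F^*$ is the Legendre transform, then $F(v) \geq \eta v - F^*(\eta)$ with equality at $(u,\rho)$, and $\int F^*(\eta)$ is constant on $\RR(\rho)$.

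From now on $(u,\rho)$ is a minimizing configuration and $m = \norm{\rho}_\infty$. We may assume $m>0$. Taking $\eta=\rho$ in \eqref{e_min} gives
\begin{equation}\label{e_el}
-\lap u = \Phi'(u)\rho,
\end{equation}
so $u \in W^{2,p}_{loc}\cap C^1$ for all $p<\infty$. The first lemma is well known \cite{B87, B89}.

\begin{lem}\label{t_profile}
There is a nondecreasing $f:\R\to[-m,m]$ with $\rho = f(u)$ a.e.
\end{lem}

\begin{proof}
Suppose that $S_1 \subset \set{\rho>\si}$ and $S_2 \subset \set{\rho\leq\si}$ have the same small positive measure and $\sup_{S_1}u<\inf_{S_2}u$. Exchanging the values of $\rho$ by a measure preserving bijection between $S_1$ and $S_2$ lowers $\E(u,\cdot)$, which is impossible. Hence, up to null sets, $\set{\rho>\si}$ lies between $\set{u>t}$ and $\set{u\geq t}$ for some $t \in [-\infty,\infty]$. On a level set of $u$ we have $\lap u = 0$ a.e., so $\rho=0$ a.e. there. Thus $\set{\rho>\si}$ is one of these two sets, up to a null set. Letting $\si$ run through the rationals gives $f$.
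\end{proof}

We take $\rho = f(u)$ everywhere and put
\[
K_\si = \set{\rho>\si}, \qquad t_\si = \inf\set{t : f(t)>\si}.
\]
Then $K_\si$ is either $\set{u>t_\si}$ or $\set{u\geq t_\si}$. Call a disc $B_R(x_0)$ \emph{admissible} if $B_{2R}(x_0)\subset\Om$ and, in the membrane case, $R^2m\leq 1$. For a test function $\vp$ define
\[
\Gamma_\vp(\si) = \sup\Big\{\int_{S^+}\Phi(u+\vp) - \int_{S^-}\Phi(u+\vp)\Big\} \geq 0,
\]
the supremum being over $S^+\subset\Om\setminus K_\si$ and $S^-\subset K_\si$ with $\abs{S^+}=\abs{S^-}$. The point of the next lemma is that these sets may be chosen independently for each $\si$.

\begin{lem}\label{t_exchange}
Let $B$ be an admissible disc. There is $\de_0>0$ such that every Lipschitz $\vp$ supported in $\overline B$ with $\abs{\vp}\leq\de_0$ satisfies
\[
\int_\R \Gamma_\vp(\si)\,d\si \leq \int \abs{D\vp}^2 .
\]
\end{lem}

\begin{proof}
In the membrane case take $\de_0<\inf_B u$. Let $w = \Phi(u+\vp)$. By Ryff's theorem \cite{Ryff} there is a measure preserving map $T:\Om\to(0,\abs{\Om})$ with $w = w^*\circ T$, where $*$ denotes the decreasing rearrangement. Let $\eta = \rho^*\circ T \in \RR(\rho)$. The set $K'_\si = \set{\eta>\si}$ maximizes $\int_K w$ among sets $K$ of measure $\abs{K_\si}$. Therefore $\Gamma_\vp(\si) = \int_{K'_\si}w - \int_{K_\si}w$, and
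\[
\int_\R\Gamma_\vp\,d\si = \int_\Om(\eta-\rho)w.
\]

For a.e. $x\in K'_\si\setminus K_\si$ and $y\in K_\si\setminus K'_\si$ we have
\[
u(x)\leq t_\si\leq u(y)\leq u(x)+2\de_0.
\]
These two sets have equal measure, and one of them misses $\set{u=t_\si}$. So
\[
\abs{K'_\si\triangle K_\si}\leq 2\abs{\set{0<\abs{u-t_\si}\leq 2\de_0}}.
\]
Integrating over $\abs{\si}\leq m$, dominated convergence gives $\norm{\eta-\rho}_1<\ep_0$ when $\de_0$ is small. Now \eqref{e_min} and \eqref{e_el} yield
\[
\int_\Om(\eta-\rho)w \leq \frac12\int\abs{D\vp}^2 - \frac{\Phi''}{2}\int\rho\vp^2 \leq \int\abs{D\vp}^2 .
\]
The last step is Poincar\'e's inequality on $B$.
\end{proof}

Fix a center, which we take to be the origin. For a set $J$ of radii let $\ell(J) = \int_J dr/r$. Let $I_\si$ be the set of radii $r$ for which $\p B_r$ meets both $K_\si$ and its complement in sets of positive length. Write $o_h(r)$ for the essential oscillation of a function $h$ on $\p B_r$. Then
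\begin{equation}\label{e_osc}
o_\rho(r) = \abs{\set{\si : r\in I_\si}}.
\end{equation}
If $r\in I_\si$, then $t_\si$ belongs to the interval $u(\p B_r)$. Conversely, if $t_\si$ is an interior point of this interval, then $r\in I_\si$.

\begin{lem}\label{t_key}
Let $B_R$ be admissible and let $J\subset(0,R)$ be measurable and bounded away from $0$. Assume that $\abs{Du}\leq\La r$ on $\p B_r$ for all $r\in J$, where $\La>0$. Then
\[
\big(\inf_{B_R}\Phi'(u)\big)\int_\R \ell(I_\si\cap J)^3\,d\si \leq 432\pi\,\La\,\ell(J).
\]
\end{lem}

\begin{proof}
Let $\vp(x) = \ell(J\cap(\abs{x},\infty))$. This function is Lipschitz, nonnegative and supported in $\overline{B_R}$, and $\int\abs{D\vp}^2 = 2\pi\ell(J)$.

Fix $\si$ with $l = \ell(I_\si\cap J)/3>0$. Cut $I_\si\cap J$ into three consecutive parts of $\ell$-measure $l$. Call the innermost part $J^+$ and the outermost part $J^-$. The values of $\vp$ over $J^+$ exceed its values over $J^-$ by at least $l$.

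Let $\de>0$ and $\tau = \de l/(4\La)$. For $r\in J^+$, we claim that the set
\[
\set{x\in\p B_r\setminus K_\si : u(x)\geq t_\si-\La\tau}
\]
either is all of $\p B_r\setminus K_\si$ or has length at least $\tau/r$. Indeed, if $u<t_\si-\La\tau$ somewhere on the circle, then there is an arc along which $u$ rises from $t_\si-\La\tau$ to $t_\si$ and stays strictly between these values. The gradient bound shows that this arc has length at least $\tau/r$.

Since $\p B_r\setminus K_\si$ has positive length, dominated convergence shows that the union of these sets over $r\in J^+$ has area at least $(1-o(1))\tau l$ as $\de\to0$. The same holds for the union over $r\in J^-$ of the sets $\set{x\in\p B_r\cap K_\si : u\leq t_\si+\La\tau}$. Choose subsets $S^+$ and $S^-$ of the two unions with the same area $(1-o(1))\tau l$. The values of $u+\de\vp$ on $S^+$ exceed those on $S^-$ by at least $\de l-2\La\tau = \de l/2$. Hence
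\[
\liminf_{\de\to0}\de^{-2}\,\Gamma_{\de\vp}(\si) \geq \frac{l^3}{8\La}\inf_{B_R}\Phi'(u).
\]
The result follows from lemma \ref{t_exchange} and Fatou's lemma.
\end{proof}

\section{A regularity criterion}\label{s_criterion}
This section does not use minimality. Let $u\in C^1(\overline{B_1})$ and $\om=-\lap u$, and assume
\[
\abs{\om}\leq M,\qquad \osc_{B_1}Du\leq M .
\]
Constants depend only on $M$. Let $N(x) = -\frac1{2\pi}\log\abs{x}$ and define
\[
A(r) = D^2\big[u-N*(\om\chi_{B_r})\big](0),\qquad a(r) = \abs{A(r)},\qquad g=\abs{Du(0)},
\]
where we use the operator norm. The function in brackets is harmonic in $B_r$, so $A(r)$ has eigenvalues $\pm a(r)$. We have
\begin{equation}\label{e_A}
A(r)-A(r') = \int_{r<\abs{y}<r'}D^2N(y)\,\om(y)\,dy .
\end{equation}
The kernel $D^2N$ has norm $1/(2\pi\abs{y}^2)$ and integral zero over every half circle centered at the origin. In particular
\begin{equation}\label{e_Aprime}
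\abs{rA'(r)}\leq o_\om(r)\quad\text{for a.e. } r.
\end{equation}

\begin{lem}\label{t_expansion}
Let $\bar\om(r)$ be the mean of $\om$ over $B_r$. For $\abs{x}=r\leq1/2$,
\[
Du(x) = Du(0)+A(r)x-\tfrac12\bar\om(r)x+\xi(x),
\]
where
\[
\frac{\abs{\xi(x)}}{r}\leq Cr+C\int_0^1k\Big(\frac tr\Big)o_\om(t)\,\frac{dt}t,\qquad k(t) = \min\Big(t,\frac1t\Big)\Big(1+\log^+\frac1{\abs{1-t}}\Big).
\]
\end{lem}

\begin{proof}
Write $u = h+N*(\om\chi_{B_1})$. The function $h$ is harmonic, with $\abs{D^2h}+\abs{D^3h}\leq C$ on $B_{1/2}$. It contributes $O(r^2)$ to $\xi$.

Split $\om$ into its circular means and a remainder $\tilde\om$, so that $\abs{\tilde\om(y)}\leq o_\om(\abs{y})$. The potential of the first part has gradient $-\frac12\bar\om(r)x$ and does not affect $A$. The remainder contributes
\[
\int_{B_1}\big[DN(x-y)-DN(-y)-\chi_{\set{\abs{y}>r}}D^2N(y)x\big]\tilde\om(y)\,dy
\]
to $\xi$. The integral of the absolute value of the bracket over $\abs{y}=t$ is at most $C$ for $t<r/2$, at most $Cr^2/t^2$ for $t>2r$, and at most $C(1+\log^+(r/\abs{r-t}))$ in between. This is the stated bound.
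\end{proof}

Since $\int_0^\infty k\,dt/t<\infty$, there is $C_0\geq1$ such that for $\abs{x}\leq r\leq 1/2$,
\begin{equation}\label{e_taylor}
\begin{gathered}
a(1/2)\leq C_0,\qquad \abs{rA'(r)}\leq C_0,\\
\abs{Du(x)-Du(0)-A(r)x}\leq C_0r,\\
\abs{u(x)-u(0)-Du(0)\cdot x-\tfrac12x\cdot A(r)x}\leq C_0r^2.
\end{gathered}
\end{equation}
Here we replaced $A(\abs{x})$ by $A(r)$, at a cost of $C\abs{x}\log(r/\abs{x})\leq Cr$. Thus $Du$ satisfies a Lipschitz bound at the origin as soon as $a$ is bounded.

The next lemma says that $A$ essentially stops moving once the gradient dominates. It is a quantitative form of the familiar fact that rough nonlinearities are harmless away from critical points.

\begin{lem}\label{t_gradient}
Assume that $\om = b\,F(u)$, where $\abs{b},\abs{F}\leq M$, $b$ is Lipschitz and $F$ has total variation $V$. Suppose that $g\geq\kappa r_0(1+a(r_0))$ for some $r_0\leq1/2$ and $0<\kappa\leq1$. Then
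\[
\abs{A(r)-A(r_0)}\leq C\big(V/\kappa+\norm{Db}_\infty\big)\quad\text{for } 0<r\leq r_0 .
\]
\end{lem}

\begin{proof}
We use \eqref{e_A}. Replacing $b$ by $b(0)$ costs $C\norm{Db}_\infty$.

Let $p(y) = u(0)+Du(0)\cdot y$. By \eqref{e_taylor}, for $r\leq r_0$ we have $\abs{u-p}\leq s(r)$ on $B_r$, where
\[
s(r) = Cr^2(1+a(r_0))\Big(1+\log\frac{r_0}r\Big).
\]
Write $F$ as a difference of monotone functions and integrate along lines parallel to $Du(0)$. This gives
\[
\int_{B_r}\abs{F(u)-F(p)}\leq \frac{4r\,s(r)}{g}V\leq \frac{CV}{\kappa}\,r^2\,\frac r{r_0}\Big(1+\log\frac{r_0}r\Big).
\]
Summing over $r=2^{-j}r_0$, we see that replacing $F(u)$ by $F(p)$ costs $CV/\kappa$.

Finally, $F(p)$ is a constant plus a superposition, of total mass at most $V$, of characteristic functions of half-planes. Consider a half-plane whose edge is at distance $d$ from the origin. For $t<d$ it contains or misses $\p B_t$. For $t>d$ it meets $\p B_t$ in an arc that differs from a half circle by an angle of at most $\pi d/t$. Its contribution to \eqref{e_A} is therefore bounded by an absolute constant.
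\end{proof}

\section{$C^{1,1}$ regularity}\label{s_C11}
We return to a minimizing configuration.

\begin{thm}\label{t_pointwise}
Let $B_R(x_0)$ be admissible and
\[
P = m\,\Phi'(u(x_0))+R^{-1}\osc_{B_R(x_0)}Du .
\]
Then $\abs{Du(x)-Du(x_0)}\leq CP\abs{x-x_0}$ for $\abs{x-x_0}\leq R/2$, with an absolute constant $C$.
\end{thm}

\begin{proof}
Put $\phi_0=\Phi'(u(x_0))$ and $b(x) = \Phi'(u(x_0+Rx))/\phi_0$. In the flow case $b=1$. In the membrane case, Harnack's inequality and the interior gradient estimate bound $b$, $1/b$ and $\abs{Db}$ on $B_1$ by an absolute constant. Replace $u$ and $\rho$ by
\[
\frac{u(x_0+Rx)}{R^2P}\qquad\text{and}\qquad\frac{\phi_0\,\rho(x_0+Rx)}{P},
\]
and rescale $f$ accordingly. Then, with an absolute constant $M$, we have in $B_1$
\begin{equation}\label{e_normal}
\om=-\lap u = b\,f(u),\qquad \abs{f}\leq1,\qquad\abs{b}+\abs{Db}\leq M,\qquad\osc Du\leq1 .
\end{equation}
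Lemma \ref{t_key} becomes
\begin{equation}\label{e_key}
\int_\R\ell(I_\si\cap J)^3\,d\si\leq M\La\,\ell(J)\quad\text{if }\abs{Du}\leq\La t\text{ on }\p B_t\text{ for all }t\in J.
\end{equation}
If in addition $u(\p B_r)$ lies in the interior of $u(\p B_t)$ for all $t\in J$, then $r\in I_\si$ implies $J\subset I_\si$. In that case \eqref{e_osc} and \eqref{e_key} give
\begin{equation}\label{e_nested}
o_\rho(r)\leq M\La\,\ell(J)^{-2}.
\end{equation}

By \eqref{e_taylor} it is enough to bound $a$ on $(0,1/2]$. Let $C_1=10C_0$ and suppose that $a(r_2)>C_1$. There is $r_1\in(r_2,1/2)$ with $a(r_1)=C_1$ and $a\geq C_1$ on $[r_2,r_1]$. Let $r_*$ be the largest $r\in[r_2,r_1]$ with $g\geq ra(r)/10$, and let $r_*=r_2$ if there is none. Lemma \ref{t_gradient} gives
\[
a(r_2)\leq a(r_*)+C.
\]

Now let $r_*<r\leq r_1$. Since $g<ra(r)/10$ and $C_0\leq a(r)/10$, we have on $\p B_r$
\[
\abs{Du}\leq2a(r)r,\qquad\abs{u-u(0)-\tfrac12x\cdot A(r)x}\leq a(r)r^2/5 .
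\]
The eigenvalues of $A(r)$ are $\pm a(r)$, so
\[
\Big[-\frac3{10},\frac3{10}\Big]\subset\frac{u(\p B_r)-u(0)}{a(r)r^2}\subset\Big[-\frac7{10},\frac7{10}\Big].
\]
Also $\abs{ra'}\leq a/10$, so $a(t)t^2\geq3a(r)r^2$ for $3r\leq t\leq r_1$. Thus \eqref{e_nested} applies with $J=[3r,r_1]$ and $\La=2a^*(r)$, where $a^*(r)=\max_{[r,r_1]}a$.

Put $n=\log(r_1/r)$. Using \eqref{e_nested} for $n\geq2$ and $o_\rho\leq2$ for $n<2$, we get
\[
o_\rho(r)\leq\frac{Ca^*(r)}{(1+n)^2}.
\]
Since $o_\om(r)\leq Mo_\rho(r)+2Mr$ and $r\leq e^{-n}$, it follows from \eqref{e_Aprime} that
\[
\Big|\frac{da}{dn}\Big|\leq\frac{Ca^*}{(1+n)^2}.
\]
Gronwall's inequality gives $a(r_*)\leq C_1e^C$. Hence $a(r_2)\leq C$.
\end{proof}

Theorem \ref{t_pointwise} shows that $Du$ is locally Lipschitz, and that $\abs{D^2u(x_0)}\leq CP$ at its points of differentiability. In the flow case take $R=d(x_0)/2$. In the membrane case take $R=\min(d(x_0)/2,m^{-1/2})$. The usual gradient estimate for $\osc Du$ then gives the interior bounds in theorems \ref{t_membrane} and \ref{t_flow}, and the first assertion of corollary \ref{t_semilinear}.

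The next result completes the proofs of these two theorems. At the boundary, positivity takes the place of the second variation.

\begin{thm}\label{t_boundary}
Assume that $\p\Om\in C^{2,\beta}$, $u\in H^1_0(\Om)$ and $u>0$ in $\Om$. Let $Q=m\sup_\Om\Phi'(u)$. Then $\norm{D^2u}_\infty\leq C(\Om)Q$.
\end{thm}

\begin{proof}
Linear theory gives $\norm{u}_{C^1(\overline\Om)}\leq C(\Om)Q$. Fix $y\in\p\Om$. By the Kellogg--Warschawski theorem \cite[Theorem 3.6]{Pom}, there is a conformal map $\zeta$ of the upper half of $B_1$ onto a neighborhood of $y$ in $\Om$ that takes the diameter into $\p\Om$ and $0$ to $y$. Both $\zeta$ and its inverse are bounded in $C^2$, uniformly in $y$.

Let $v$ be the odd extension of $Q^{-1}u\circ\zeta$ to $B_1$. Then $-\lap v=b\,F(v)$, where $b$ is the even extension of $\abs{\zeta'}^2$ and $F$ is the odd function with
\[
F(t)=Q^{-1}\Phi'(Qt)f(Qt)\quad\text{for }0<t\leq\sup v.
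\]
We extend $F$ by constants outside the range of $v$. It is bounded by $1$, and its variation is bounded by an absolute constant. So section \ref{s_criterion} applies to $v$, with $M=M(\Om)$.

By oddness, $Dv(0)=(0,g)$ and $\frac12x\cdot A(r)x=\pm a(r)x_1x_2$. We have $v\geq0$ at the points $(\mp r,r)/\sqrt2$, so \eqref{e_taylor} gives
\[
gr/\sqrt2\geq\big(a(r)/2-C_0\big)r^2.
\]
If $a$ ever reaches the value $4C_0$, then at the largest such radius $g\geq ra(r)/4$. Lemma \ref{t_gradient} then bounds $a$ at all smaller radii. In every case $a\leq C$, and so
\[
\abs{Du(x)-Du(y)}\leq C(\Om)Q\abs{x-y}\quad\text{for }x\in\Om,\ y\in\p\Om.
\]

Let $x_0\in\Om$ and $R=d(x_0)/2$. The last estimate shows that $\osc_{B_R(x_0)}Du\leq C(\Om)QR$. If $B_R(x_0)$ is admissible, we conclude by theorem \ref{t_pointwise}. If not, we are in the membrane case with $d(x_0)^{-2}\leq m$, and the interior bound already gives $\abs{D^2u(x_0)}\leq CQ$.
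\end{proof}

\section{Continuity of $D^2u$}\label{s_C2}
We now know that $D^2u$ is locally bounded, and we show that $A$ hardly moves when $\rho$ is nearly constant.

\begin{lem}\label{t_drift}
Assume \eqref{e_normal} and \eqref{e_key}, with $b$ a function of $u$. For every $\ga\in(0,1)$ there is $\ep\in(0,\ga)$ with the following property. If in $B_1$
\[
\abs{D^2u}\leq\tfrac12,\qquad\osc f\leq\ep,\qquad\abs{Db}\leq\ep,\qquad\abs{\om-\om_1}\leq\ep
\]
for some constant $\om_1$, then $\abs{A(r)-A(r')}\leq C\ga$ for all $r,r'\in(0,\ep]$. Here $C$ depends only on $M$.
\end{lem}

\begin{proof}
Let $H(r)=A(r)-\frac12\om_1I$. Since $o_\om\leq2\ep$, lemma \ref{t_expansion} and \eqref{e_Aprime} give
\begin{equation}\label{e_H}
\abs{Du(x)-Du(0)-H(r)x}\leq C\ep r\quad\text{for }\abs{x}\leq r\leq\ep .
\end{equation}
In particular $a\leq C$. Let $r_*=\min(\ep,10g/\ga)$. By lemma \ref{t_gradient}, $A$ varies by at most $C\ep/\ga$ on $(0,r_*]$. So we may assume $r_*<\ep$ and consider only radii in $T_0=(r_*,\ep]$. For these radii $g\leq\ga r/10$, and for small $\ep$ we have on $\p B_r$
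\begin{equation}\label{e_quad}
\abs{Du}\leq r,\qquad\abs{u-u(0)}\leq r^2,\qquad\abs{u-u(0)-\tfrac12x\cdot H(r)x}\leq\ga r^2/4 .
\end{equation}
Note that $I_\si$ is empty for $\si$ outside an interval of length $\ep$.

\emph{Step 1: the size of $A$.} Let $a_0=\abs{\om_1}/2$, and let $T\subset T_0$ be an interval on which $\abs{a-a_0}\geq\ga$. On $T$ both eigenvalues $-\frac12\om_1\pm a$ of $H$ have modulus at least $\ga$.

If $a<a_0$ on $T$, they have the same sign. Then $\ga r^2/4\leq\abs{u-u(0)}\leq r^2$ on $\p B_r$ for $r\in T$. So $\ell(I_\si\cap T)\leq\log(4/\ga)$ for every $\si$, and \eqref{e_osc} gives
\[
\int_To_\rho\,\frac{dr}r\leq\ep\log(4/\ga).
\]

If $a>a_0$ on $T$, they have opposite signs, and $u(\p B_t)-u(0)$ contains $[-\ga t^2/4,\ga t^2/4]$ for $t\in T$. So for $r\in T$ we can use \eqref{e_nested} with $J=\set{t\in T:t>2r/\sqrt\ga}$ and $\La=1$. Together with $o_\rho\leq\ep$, this gives
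\[
\int_To_\rho\,\frac{dr}r\leq\ep\log(4/\ga)+\int_0^\infty\min(\ep,Mn^{-2})\,dn\leq\ep\log(4/\ga)+C\sqrt\ep .
\]

Recall \eqref{e_Aprime} and $o_\om\leq Mo_\rho+2\ep r$. In both cases $A$ varies by at most $\ga$ on $T$ when $\ep$ is small. If we can take $T=T_0$, the proof is finished. Otherwise $\abs{a-a_0}\leq2\ga$ on all of $T_0$. If $a_0\leq3\ga$ we are again finished. It remains to treat the case
\begin{equation}\label{e_circle}
a\geq\ga\quad\text{and}\quad\osc a\leq4\ga\quad\text{on }T_0 ,
\end{equation}
in which $A$ might still rotate.

\emph{Step 2: a square function bound.} Let $\tau>0$, and let $J$ be a subset of $\set{r\in T_0:o_\rho(r)>\tau}$ that is bounded away from $0$. By \eqref{e_osc}, H\"older's inequality and \eqref{e_key},
\[
\tau\,\ell(J)\leq\int\ell(I_\si\cap J)\,d\si\leq\ep^{2/3}\big(M\ell(J)\big)^{1/3}.
\]
So $\ell(J)\leq C\ep\tau^{-3/2}$. Since $o_\rho\leq\ep$, we obtain $\int_{T_0}o_\rho^2\,dr/r\leq C\ep^{3/2}$. The same bound follows for $o_\om$.

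Let $\bar\xi(r)=r^{-1}\sup_{\p B_r}\abs{\xi}$, with $\xi$ as in lemma \ref{t_expansion}. For $r\in T_0$, the radii $t\notin T_0$ contribute at most $C\ep(r_*/r+r/\ep)$ to the integral in that lemma. For the other radii we use Young's inequality with the measure $dt/t$. The result is
\begin{equation}\label{e_square}
\int_{T_0}\Big(\frac gr+\bar\xi\Big)^2\frac{dr}r\leq C(\ga^2+\ep^{3/2})\leq C\ga^2
\end{equation}
for small $\ep$.

\emph{Step 3: the direction of $A$.} Use polar coordinates $(r,\theta)$. Since $\lap u$ is a function of $u$, the product $u_\theta\lap u$ is the $\theta$-derivative of a Lipschitz function. Integrating it over $B_r$ gives the balance of angular momentum,
\[
\int_0^{2\pi}u_ru_\theta\,d\theta=0 .
\]
Separate the Fourier modes $0$ and $\pm2$ by writing
\[
u=u_0(r)+r^2\operatorname{Re}\big(z(r)e^{2i\theta}\big)+w.
\]
By orthogonality the identity becomes
\[
2\pi r^4\operatorname{Im}(\bar zz')=-\int_0^{2\pi}w_rw_\theta\,d\theta .
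\]
On $\p B_r$ the polar components of $A(r)x-\frac12\bar\om(r)x$ contain only the modes $0$ and $\pm2$. So by lemma \ref{t_expansion}, the polar components of $Dw$ are orthogonal projections of those of $Du(0)+\xi$. Hence
\[
r\abs{\operatorname{Im}(\bar zz')}\leq\Big(\frac gr+\bar\xi\Big)^2,
\]
and \eqref{e_square} gives $\int_{T_0}\abs{\operatorname{Im}(\bar zz')}\,dr\leq C\ga^2$.

Write $\frac12x\cdot A(r)x=r^2\operatorname{Re}(\alpha(r)e^{2i\theta})$ for $\abs{x}=r$, so that $\abs{\alpha}=a/2$. By \eqref{e_H}, $\abs{z-\alpha}\leq C\ep$. Let $\mu=\inf_{T_0}\abs{z}$. For small $\ep$, \eqref{e_circle} gives $\mu\geq\ga/4$ and $\abs{z}\leq\mu+C\ga$. The argument of $z$ varies by at most $C\ga^2/\mu^2$. Therefore $z$ varies by at most $C\ga+C\ga^2/\mu\leq C\ga$, and so does $A$.
\end{proof}

\begin{proof}[Proof of theorem \ref{t_C2}]
Let $\rho$ be continuous at $x_1$, and fix $\ga$. For small $R$ and $x_0\in B_R(x_1)$, rescale $B_R(x_0)$ as in the proof of theorem \ref{t_pointwise}, but with the fixed constants
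\[
\phi_0=\Phi'(u(x_1)),\qquad P=m\phi_0+2\norm{D^2u}_{L^\infty(B_{d(x_1)/2}(x_1))}.
\]
Truncate $f$ to the smallest closed interval that contains $f(u)$ a.e. in $B_{2R}(x_1)$. This changes $\rho$ in that disc only on a null set. If $R$ is small enough, the hypotheses of lemma \ref{t_drift} hold for all these $x_0$, with the same $\om_1$.

At every such $x_0$ where $Du$ is differentiable, the lemma and \eqref{e_H} give
\[
\abs{D^2u(0)-H(\ep)}\leq C\ga
\]
in the rescaled variables. The matrix $H(\ep)$ depends continuously on $x_0$. So the essential oscillation of $D^2u$ near $x_1$ is at most $CP\ga$. As $\ga$ is arbitrary, $D^2u$ is continuous at $x_1$.

Suppose now that $\rho$ is not continuous at $x_1$, and let $t=u(x_1)$. Then two distinct numbers among $f(t-)$, $f(t)$, $f(t+)$ belong to the essential range of $\rho$. But $\rho$ takes at most one value strictly between $f(t-)$ and $f(t+)$. So the essential range is not an interval. This proves the second assertion.
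\end{proof}

The argument applies to every minimizing configuration. In corollary \ref{t_semilinear}, $\rho=F'(u)$ is continuous when $F\in C^1$, so that corollary is now proved as well.

\section{Regularity of $\set{u=c}$}\label{s_interface}

\begin{proof}[Proof of theorem \ref{t_interface}]
In the membrane case we multiply $\si_1$ and $\si_2$ by $\la$. For $\si\in(\si_1,\si_2)$ the sets $K_\si$ agree up to null sets. Let $K$ be one of them and $c=t_\si$ the corresponding level. Both $K$ and $\Om\setminus K$ have positive measure.

Suppose that $u(x_0)=c$ and $Du(x_0)=0$. Choose an admissible disc $B_R(x_0)$, and a smooth connected open set $W\Subset\Om\setminus\overline{B_R(x_0)}$ that meets both $K$ and its complement in sets of positive measure. We claim that there is $c_1>0$ such that, for small $\tau$, each of the sets
\begin{equation}\label{e_reservoir}
\set{x\in W\cap K:\abs{u-c}\leq\tau},\qquad\set{x\in W\setminus K:\abs{u-c}\leq\tau}
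\end{equation}
has measure at least $c_1\tau$. For the first set this is clear if $W\cap K\cap\set{u=c}$ has positive measure. If not, then $(u-c)^+$ is not identically zero in $W$, and it vanishes on $W\setminus K$. Poincar\'e's inequality for $\min((u-c)^+,\tau)$ gives
\[
\tau\leq C\norm{Du}_{L^\infty(W)}\,\abs{W\cap\set{c<u<c+\tau}},
\]
as required. The second set is treated in the same way.

By theorem \ref{t_pointwise} there is $L\geq1/c_1$ such that $\abs{u-c}\leq Lr^2$ on $B_r(x_0)$ for small $r$. One of $B_r(x_0)\setminus K$ and $B_r(x_0)\cap K$ has measure at least $r^2$. Suppose that it is the first. By the claim we can choose $S^+\subset B_r(x_0)\setminus K$ and $S^-\subset W\cap K$, each of measure $r^2$, on which $\abs{u-c}\leq Lr^2$. Let
\[
\vp(x)=3Lr^2\min\Big(1,\frac{\log^+(R/\abs{x-x_0})}{\log(R/r)}\Big).
\]
Then $u+\vp\geq c+2Lr^2$ on $S^+$ and $u+\vp\leq c+Lr^2$ on $S^-$. Hence $\Gamma_\vp(\si)\geq\Phi'(c)Lr^4$ for $\si_1<\si<\si_2$. In the other case we use $-\vp$ and the second set in \eqref{e_reservoir}, and get the same bound up to a factor $1-o(1)$. For small $r$, lemma \ref{t_exchange} gives
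\[
\tfrac12(\si_2-\si_1)\Phi'(c)Lr^4\leq\frac{18\pi L^2r^4}{\log(R/r)} .
\]
Since $\Phi'(c)>0$, this fails as $r\to0$.

So $Du\neq0$ on $\set{u=c}$. This set is then null, and $K=\set{u>c}$ up to a null set.
\end{proof}

For finitely many materials our results take the following form.

\begin{thm}
Let $\Om\subset\R^2$ be a bounded Lipschitz domain, and let $\rho_0\geq0$ take finitely many values and be nonconstant. Let $\rho$ be a local optimizer of \eqref{e_membrane} or \eqref{e_flow}. Then $u\in C^{1,1}_{loc}(\Om)$, and the regions occupied by the different values of $\rho$ are separated by finitely many disjoint, simple, closed, real-analytic curves on which $Du\neq0$.
\end{thm}

\begin{proof}
The function $u$ is positive in $\Om$, continuous on $\overline\Om$ and zero on $\p\Om$. By theorem \ref{t_interface}, consecutive values of $\rho$ are separated by a level set $\set{u=c}$ on which $Du\neq0$. Here $c>0$, because $\set{u\leq c}$ has positive measure. This level set is therefore a compact one-dimensional manifold, that is, a finite union of disjoint simple closed curves. Different interfaces lie at different levels, since each value is taken on a set of positive measure. Near each curve, $\rho$ is constant on either side. Analyticity then follows from the known result for points where $Du\neq0$: see \cite{CGK} for membranes, and \cite{KNS} and \cite[Section 8]{MW} for flows.
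\end{proof}

\end{document}
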